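\documentclass[11pt]{article}
\usepackage[a4paper,width=150mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\til}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}

\title{Closed hyperbolic manifolds without small spin covers}
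\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Deligne and Sullivan, every closed hyperbolic manifold has a finite cover that is stably parallelizable, and in particular spin. We show that the degree of such a cover is unbounded in each dimension $n\ge4$: for every $d$, infinitely many commensurability classes contain a closed orientable hyperbolic $n$-manifold with no spin cover of degree at most $d$. As an application, in dimensions $n\ge 10$ with $n\equiv2\pmod 8$, connected sum with a fixed exotic sphere can fail to change the diffeomorphism type of a hyperbolic manifold and of all its covers up to any given degree.
\end{abstract}

\section{Introduction}

Let $M$ be a closed hyperbolic $n$-manifold. Sullivan~\cite{Su}, using his work with Deligne~\cite{DS}, proved that some finite cover of $M$ is stably parallelizable. Such a cover is spin, so we may define
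\[
 \operatorname{sp}(M)=\text{the least degree of a spin cover of }M.
\]
Manifolds and covers are connected throughout. If $n\le3$, then $\operatorname{sp}(M)\le2$, because orientable manifolds of these dimensions are stably parallelizable.

Much less is known in higher dimensions. Long and Reid~\cite{LR} gave a short proof that spin covers exist, together with an effective bound on the degree for many arithmetic manifolds of simplest type. Martelli, Riolo and Slavich~\cite{MRS} found closed orientable examples with $\operatorname{sp}(M)>1$ for all $n\ge4$. Bustamante, Reyes and Riolo~\cite{BRR} have since constructed many closed hyperbolic manifolds with nonzero Stiefel--Whitney and Pontryagin classes, and have shown that covers with nontrivial characteristic classes are plentiful.

To our knowledge, it has remained open whether $\operatorname{sp}(M)$ can be bounded in terms of $n$ alone. The known upper bounds come from congruence covers and depend on the ring over which the holonomy is defined. Lower bounds are hard to obtain because a surface on which $w_2$ is nonzero may be unwrapped by a double cover. Our main result settles the question.

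\begin{thm}\label{thm:main}
For every $n\ge4$ and $d\ge1$, there is a closed orientable hyperbolic $n$-manifold $M$ such that no cover of $M$ of degree at most $d$ is spin. Such manifolds exist in infinitely many commensurability classes.
\end{thm}

\begin{cor}
The degree of the cover in the Deligne--Sullivan theorem can be bounded in terms of the dimension $n$ if and only if $n\le3$.
\end{cor}

The proof has two parts. We first take a right-angled reflection group whose mirrors are divided into $q$ classes. Each class is a connected network of nearly tangent mirrors, and any two classes contain a pair of orthogonal mirrors. This requires a complete graph in $\partial\HH^n$, which is why we need $n\ge4$. Two nearly tangent mirrors give a short closed geodesic. If all these geodesics lift to a cover, then each class behaves there like a single mirror. We are left with $q$ anticommuting elements of the Pin group, and for large $q$ they rule out spin covers of small degree.

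We then force the short geodesics to lift, by making each of them an $m$-th power for a highly divisible $m$. In dimension $3$ one would use Dehn filling. Here we place each geodesic on a corner of angle $\pi/m$, next to a face with a free symmetry of order $m$, and we twist the gluing along that face by the symmetry.

Several ingredients are borrowed. Short geodesics obtained by reflecting in nearby hypersurfaces are due to Agol~\cite{Ag}, Belolipetsky--Thomson~\cite{BT} and Bergeron--Haglund--Wise~\cite{BHW}. Huang and Zevenbergen~\cite{HZ} constructed short geodesics with nontrivial rotational holonomy. Gluing wedges of angle $\pi/m$ goes back to Gromov and Thurston~\cite{GT}, and we use colorings as in~\cite{DJ,MRS}.

Theorem~\ref{thm:main} has a consequence for exotic smooth structures. Farrell and Jones~\cite{FJ} proved that if $M$ is a stably parallelizable closed hyperbolic manifold of dimension at least $7$ and $\Sigma$ is an exotic sphere, then $M\mathbin{\#}\Sigma$ is not diffeomorphic to $M$. They meet the hypothesis by passing to a Deligne--Sullivan cover. A cover of bounded degree does not suffice:

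\begin{thm}\label{thm:exotic}
Let $n\ge10$ with $n\equiv2\pmod8$. There is an exotic $n$-sphere $\Sigma$ such that, for every $d$, some closed orientable hyperbolic $n$-manifold $M$ has $M'\mathbin{\#}\Sigma$ diffeomorphic to $M'$ for every cover $M'\to M$ of degree at most $d$.
\end{thm}

Our construction relies on very short geodesics, and it only controls $w_2$. It leaves two questions open.

\begin{question}
Is $\operatorname{sp}(M)$ bounded, in each dimension, among arithmetic manifolds, or among manifolds whose systole is bounded below?
\end{question}

\begin{question}
Which other characteristic classes can be nonzero on all covers of degree at most $d$, for arbitrarily large $d$, in a fixed dimension?
\end{question}

\subsection*{Structure of the paper}
Section~\ref{sec:spin} gives an algebraic condition that excludes small spin covers. In Section~\ref{sec:main} we construct manifolds satisfying it and prove Theorem~\ref{thm:main}. Theorem~\ref{thm:exotic} is proved in Section~\ref{sec:exotic}.

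\section{Spin structures}\label{sec:spin}

We use the hyperboloid model $\HH^n\subset\RR^{n,1}$ and write $\overline{\HH}{}^n=\HH^n\cup\partial\HH^n$. A \emph{unit vector} is a vector $v$ with $\ip vv=1$. It determines a hyperplane $v^\perp$, a reflection $r_v$, and a \emph{cap} $B(v)$, the closure in $\overline{\HH}{}^n$ of $\{x\in\HH^n:\ip xv\ge0\}$. If some point lies in neither $B(v)$ nor $B(w)$, then these caps are disjoint exactly when $\ip vw<-1$.

Let $\mathrm{Pin}$ be the group generated by the unit vectors in the Clifford algebra of $\RR^{n,1}$, with the convention $v^2=\ip vv$. Orthogonal vectors anticommute. The assignment $v\mapsto r_v$ extends to a double cover $\mathrm{Pin}\to\Isom(\HH^n)$ with kernel $\{\pm1\}$, which is connected over $\Isom^+(\HH^n)$. We write $\til\Lambda$ for the preimage of a subgroup $\Lambda$.

The oriented frame bundle of an orientable manifold $\HH^n/\Lambda$ is $\Lambda\backslash\Isom^+(\HH^n)$. Hence the manifold is spin if and only if $\til\Lambda$ has a subgroup of index $2$ that does not contain $-1$; see~\cite{LR}.

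\begin{lemma}\label{lem:perm}
If a hyperbolic manifold $\HH^n/\Lambda$ has a spin cover of degree at most $d$, then there is a homomorphism $\theta$ from $\til\Lambda$ to the symmetric group $\mathfrak S_{2d}$ with $\theta(-1)\ne1$.
\end{lemma}
\begin{proof}
The group $\til\Lambda$ has a subgroup of index at most $2d$ that does not contain $-1$. Let it act on the cosets.
\end{proof}

\begin{defin}
A \emph{linked system} is a finite set $\cP$ of unit vectors, partitioned into \emph{classes}, together with a set of pairs called \emph{links} and a point $o\in\HH^n$ outside all the caps $B(p)$, $p\in\cP$, such that:
\begin{enumerate}[label=(L\arabic*)]
\item distinct $p,p'\in\cP$ satisfy $\ip p{p'}<-1$ or $\ip p{p'}=0$, and each vector of $\cP$ is orthogonal to at most one other;
\item each link lies in one class, and the links make each class a connected graph with at least one edge;
\item any two classes contain a pair of orthogonal vectors, and no single class does.
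\end{enumerate}
\end{defin}

By (L1), the reflections $r_p$ generate a right-angled Coxeter group $W$. Suppose there are $3\ell$ classes. Color the classes numbered $3i-2$, $3i-1$, $3i$ by the three nonzero vectors in the $i$-th summand of $(\ZZ_2^2)^\ell$. Distinct classes get distinct nonzero colors. We obtain a homomorphism $\lambda\colon W\to\ZZ_2^{2\ell}$, and we set $H=\ker\lambda$.

\begin{prop}\label{prop:criterion}
Let $m=(2d)!$, and consider a linked system with $3\ell$ classes, where $\ell=m+1$. Let $\HH^n/\Lambda$ be a hyperbolic manifold with $H<\Lambda$. Suppose that $\til w\,pp'\,\til w^{-1}$ is an $m$-th power in $\til\Lambda$ for every link $\{p,p'\}$ and every $\til w\in\til W$. Then $\HH^n/\Lambda$ has no spin cover of degree at most $d$.
\end{prop}
\begin{proof}
Let $\theta\colon\til\Lambda\to\mathfrak S_{2d}$ be any homomorphism. It kills all $m$-th powers, so it kills the normal closure $K$ in $\til W$ of the elements $pp'$ given by the links.

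By (L2), all vectors of one class have the same image in $\til W/K$. By (L3), the images of distinct classes anticommute. Choose a vector $p_a$ in the $a$-th class, and set $h_i=p_{3i-2}p_{3i-1}p_{3i}$. Then $h_i\in\til H$. For $i\ne j$, exchanging $h_i$ and $h_j$ takes nine swaps, so $h_ih_j\equiv-h_jh_i$ modulo $K$. Since $\ell>|\mathfrak S_{2d}|$, we have $\theta(h_i)=\theta(h_j)$ for some $i\neq j$. Hence $\theta(-1)=1$, and Lemma~\ref{lem:perm} applies.
\end{proof}

\section{The main theorem}\label{sec:main}

Fix $n\ge4$, an even integer $m\ge4$, and a number of classes $q=3\ell$. Let $k=\QQ(\cos(\pi/m))$. This field is totally real, differs from $\QQ$, and contains $\sin(\pi/m)$.

An \emph{admissible $k$-structure} is the $k$-span $V_k$ of a basis of $\RR^{n,1}$, such that the form is $k$-valued on $V_k$ and all its nontrivial Galois conjugates are positive definite. We call the vectors of $V_k$, and the subspaces and isometries defined over $k$, \emph{rational}. No nonzero rational vector is isotropic. The rational isometries of a rational subspace are dense in its real orthogonal group, because that group is generated by reflections.

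\subsection{A rational linked system}

\begin{prop}\label{prop:system}
There are arbitrarily small $\varepsilon>0$ with $\cosh\varepsilon\in k$ for which the following exist: an admissible $k$-structure, and a linked system $\cP$ of rational vectors with $q$ classes, such that $\ip p{p'}=-\cosh(m\varepsilon)$ for every link $\{p,p'\}$.

Moreover, for each link $j=\{p,p'\}$ there are a rational orthonormal pair $s_j,z_j$ orthogonal to $p$ and $p'$, and an open set $U_j\subset\overline{\HH}{}^n$, such that:
\begin{enumerate}[label=(\alph*)]
\item $U_j$ contains $B(s_j)$ and $B(s'_j)$, where $s_j'=-\cos(\pi/m)s_j+\sin(\pi/m)z_j$;
\item the closures $\overline U_j$ are pairwise disjoint, and $\overline U_j$ misses $o$ and the caps of all vectors of $\cP\setminus\{p,p'\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A model with tangencies.} Write $\partial\HH^n=(\RR\times\RR^{n-2})\cup\{\infty\}$, let $x$ be the first coordinate, and call $\RR\times\{0\}$ the axis. We identify a closed ball with the unit vector whose cap meets $\partial\HH^n$ in that ball. Externally tangent balls have inner product $-1$.

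Let $u,u'$ be the balls of radius $\sqrt2$ centered at $(-1,0)$ and $(1,0)$. They are orthogonal. Choose a chain of small balls $c_0,\dots,c_L$, with centers in one half-plane bounded by the axis, as follows. The ball $c_0$ is centered on $\{x=0\}$ and is tangent to $u$ and $u'$. The ball $c_L$ is centered on $\{x=3\}$, and the others lie in $\{0<x<3\}$. Consecutive balls are tangent, and the chain has no other contacts with itself or with $u\cup u'$. If the balls are small enough, the chain lies in a thin wedge around the half-plane. Since $n-2\ge2$, there are rotations $\rho_1,\dots,\rho_q$ about the axis that carry this wedge to $q$ wedges meeting only along the axis.

Let $\sigma'$ and $\sigma$ be the reflections in $\{x=0\}$ and $\{x=3\}$, and let $\tau=\sigma\sigma'$. Put the balls
\[
 \rho_a\tau^hc_i\quad\text{and}\quad\rho_a\tau^h\sigma'c_i\qquad\Bigl(0\le i\le L,\ \ 0\le h<\tbinom q2\Bigr)
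\]
in class $a$. Since $\sigma'c_0=c_0$ and $\sigma c_L=c_L$, they form a single chain, and we link its consecutive balls. Now enumerate the pairs of classes $a<b$ by the index $h$. Put $\tau^hu$ in class $a$ and link it to $\rho_a\tau^hc_0$. Put $\tau^hu'$ in class $b$ and link it to $\rho_b\tau^hc_0$.

The pairs $\tau^hu,\tau^hu'$ are orthogonal, and any other two balls are tangent or disjoint. Conditions (L2) and (L3) hold. The two balls of a link $j$ touch at a point $\xi_j$ that lies in no other ball. Choose $o$ outside all the caps, and choose neighborhoods $U_j$ of the points $\xi_j$ satisfying~(b).

\emph{Perturbation.} The configuration is determined by the following data:
\begin{itemize}
\item the vectors $u,u',c_0,\dots,c_L$;
\item a $3$-dimensional subspace $E\ni u,u'$ of signature $(2,1)$, corresponding to the axis;
\item a spacelike vector $e\in E\cap c_L^\perp$, and isometries $\rho_a$ fixing $E$ pointwise.
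\end{itemize}
Here $\sigma$ and $\sigma'$ are the reflections along $e$ and $u-u'$. Suppose that we have nearby data with
\begin{equation}\label{eq:kappa}
 \ip u{u'}=0,\qquad\ip u{c_0}=\ip{u'}{c_0}=\ip{c_i}{c_{i+1}}=-\kappa,\qquad\kappa>1 .
\end{equation}
Then the same recipe gives a linked system satisfying~(b), in which every pair that was tangent has inner product $-\kappa$. Real data of this kind exist, and tend to the model as $\kappa\to1$. To find them, adjust $c_0,\dots,c_L$ in turn by the implicit function theorem, and then adjust $e$.

By weak approximation, choose $\cosh\varepsilon\in k$ slightly larger than $1$, with all its other conjugates close to $\cos(\pi/2m)$. The number $\kappa=\cosh(m\varepsilon)$ is the $m$-th Chebyshev polynomial evaluated at $\cosh\varepsilon$. So $\kappa\in k$, and its other conjugates are close to $0$. Take real data for this $\kappa$. Let $V_k$ be spanned by $u,u',c_0$ and an orthonormal basis of their orthogonal complement. The form on $V_k$ is equivalent to $\langle1-2\kappa^2,1,\dots,1\rangle$, so it is admissible.

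Set $c_{-1}=u$. By Witt's theorem, $c_{i+1}$ is the image of $c_{i-1}$ under a real isometry fixing $c_i$. Approximating these isometries by rational ones, we make $c_1,\dots,c_L$ rational in turn while keeping~\eqref{eq:kappa}. Finally we approximate $E$, $e$ and the $\rho_a$ by rational data.

\emph{The vectors $s_j,z_j$.} Let $j=\{p,p'\}$ be a link. By Witt's theorem over $k$, the pair $(p,p')$ is the image of $(u,c_0)$ under a rational isometry. Hence $\{p,p'\}^\perp$ contains a rational orthonormal pair, and such pairs are dense among its real orthonormal pairs. It therefore suffices to find a real pair satisfying~(a).

Let $o'$ be the component of $o$ orthogonal to $p$ and $p'$. Its norm is the hyperbolic sine of the distance from $o$ to the line $\HH^n\cap\operatorname{span}(p,p')$. This distance tends to infinity as the data tend to the model, where $\operatorname{span}(p,p')$ is degenerate. Choose $s_j,z_j$ so that $o'$ is a negative multiple of $s_j+s_j'$. Then
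\[
 \ip o{s_j}=\ip o{s_j'}=-|o'|\sin(\pi/2m)\longrightarrow-\infty,
\]
so the caps $B(s_j)$ and $B(s_j')$ become arbitrarily small. Each of them meets both $B(p)$ and $B(p')$, so they converge to $\xi_j$ and eventually lie in $U_j$.
\end{proof}

We fix such a system. When only one link $j=\{p,p'\}$ is involved, we write $s,z,s'$ for $s_j,z_j,s'_j$. Put $S_j=s_j^\perp$.

Let $\alpha_j$ be the common perpendicular segment of $p^\perp$ and $p'^\perp$. It has length $m\varepsilon$ and lies in $S_j\cap z^\perp$. It is cut into $m$ equal parts by the hyperplanes $t_i^\perp$, where
\[
 t_i=\frac{\sinh((m-i)\varepsilon)\,p-\sinh(i\varepsilon)\,p'}{\sinh(m\varepsilon)},\qquad0\le i\le m .
\]
These unit vectors are rational, because $\sinh(i\varepsilon)/\sinh\varepsilon$ is an integer polynomial in $\cosh\varepsilon$.

The reflections $r_s$ and $r_{s'}$ generate a dihedral group $\Delta_j$ of order $2m$. The hyperplanes of its $m$ reflections form the $j$-th \emph{pencil}. They have rational unit normals, they include $z^\perp$, and they lie in $B(s)\cup B(s')\subset U_j$.

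The \emph{base hyperplanes} are the members of the pencils and the \emph{mirrors} $p^\perp$, $p\in\cP$. Two base hyperplanes are at positive distance, except in three cases:
\begin{itemize}
\item they are orthogonal mirrors;
\item they belong to the same pencil;
\item one is in the $j$-th pencil and the other is a mirror of the link $j$, in which case they are orthogonal.
\end{itemize}

\subsection{Arithmetic groups}

The stabilizer in $\Isom(\HH^n)$ of an $\mathcal O_k$-lattice in $V_k$ is a cocompact lattice. By an \emph{arithmetic group} we mean a group of rational isometries commensurable with it. The orbit of a rational hyperplane under such a group is locally finite, and the stabilizer of the hyperplane acts cocompactly on it. We use the following theorem.

\begin{thm}[Bergeron--Haglund--Wise~\cite{BHW}, Minasyan~\cite{Mi}]\label{thm:sep}
In an arithmetic group, every convex cocompact subgroup is closed in the profinite topology, and so is every product of two such subgroups.
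\end{thm}

Let $\mathbb B_R$ denote the ball of radius $R$ about $o$.

\begin{lemma}\label{lem:deep}
Let $\cV$ be a finite set of rational unit vectors and let $R>1$. There is a torsion-free arithmetic group in which every element $\gamma$ satisfies the following, for all $v,w\in\cV$:
\begin{enumerate}[label=(\roman*)]
\item $\ip{\gamma v}w=\ip vw$ or $|\ip{\gamma v}w|>R$;
\item $\gamma v=v$ or $\gamma v^\perp$ misses $\mathbb B_R$;
\item $\gamma=1$ or $\dist(o,\gamma o)>R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an $\mathcal O_k$-lattice $\mathcal L\supset\cV$, and consider the isometries that preserve $\mathcal L$ and are trivial on $\mathcal L/N\mathcal L$, for a large integer $N$. The vector $\gamma v-v$ lies in $N\mathcal L$. Its nontrivial conjugates are bounded independently of $\gamma$, since the conjugate forms are definite. So it is either zero or large, and the same holds for $\ip{\gamma v-v}w$. This gives (i) and (ii). Property (iii) and torsion-freeness hold for large $N$ as well.
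\end{proof}

Let $C_j$ be the orthogonal projection of $\overline{\HH}{}^n\setminus U_j$ to $S_j$. It is a compact subset of $\HH^n$, because $U_j$ is a neighborhood of the closure of $S_j$. Since the sets $\overline U_j$ are disjoint, the Gromov products at $o$ of points in different sets $U_j$ are bounded by a constant $A$. Choose $R$ so large that:
\begin{enumerate}[label=(R\arabic*)]
\item the interior of $\mathbb B_{R/2}$ contains all the $\alpha_j$ and $C_j$, and $R\sin^2(\pi/m)>2$;
\item every cap that misses $\mathbb B_R$ and meets $S_j$ lies in $U_j$;
\item broken geodesics with segments longer than $R$, and with Gromov products at most $A$ at the corners, are uniform quasi-geodesics.
\end{enumerate}
Let $\Gamma_0$ be given by Lemma~\ref{lem:deep} for this $R$ and the unit normals of the base hyperplanes. Set
\[
 \Gamma_j=\bigcap_{g\in\Delta_j}g\Gamma_0g^{-1},\qquad\widehat\Gamma_j=\Gamma_j\Delta_j,\qquad\Gamma=\bigcap_j\Gamma_j .
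\]
All of these are arithmetic groups.

By (i), each $\Gamma_0$-translate of a base hyperplane comes from a unique base hyperplane, which we call its \emph{type}. Also by (i), \emph{two distinct translates can meet only if their types are distinct and meet, and then the angles agree}. No element of $\Gamma_0$ reverses the normal of a base hyperplane.

\subsection{Symmetric faces}

For each link we now construct a face with a symmetry of order $m$. We call the codimension-one faces of a polyhedron in $S_j$ its \emph{walls}.

\begin{lemma}\label{lem:face}
For each link $j=\{p,p'\}$ there are a convex polyhedron $\til F_j\subset S_j$ containing $\alpha_j$, and a group $D_j<\Stab_\Gamma(s)$ preserving it with compact quotient $F_j$, such that:
\begin{enumerate}[label=(\alph*)]
\item The outward unit normal in $S_j$ of each wall has the form $\pm\gamma p$ or $\pm\gamma p'$ (an \emph{end wall}), or $\pm\gamma z$ (a \emph{side wall} of sign $\pm$), with $\gamma\in\Stab_\Gamma(s)$. The vectors $p,p',z$ occur as outward normals.
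\item The double of $F_j$ along its end walls has an isometry $\varphi_j$ that generates a free action of $\ZZ_m$ and preserves the signs of the side walls. It preserves the closed geodesic formed by the two copies of $\alpha_j$, and it lifts to the translation $y_j=r_{t_0}r_{t_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_1=1$ and $w_{i+1}=w_ir_t$, where $t=t_1$ for odd $i$ and $t=t_0$ for even $i$. Then $w_i$ maps the first of the $m$ parts of $\alpha_j$ to the $i$-th, and it fixes $s$ and $z$. Choose a finite-index subgroup $G<\Stab_\Gamma(s)$ that satisfies the conclusions of Lemma~\ref{lem:deep} for $\{t_0,t_1,z\}$ and has $w_iGw_i^{-1}<\Gamma$ for $1\le i\le m$.

The $G$-translates of $t_0^\perp$, $t_1^\perp$ and $z^\perp$ cut $S_j$ into right-angled polyhedra. One of them, $C$, contains the first part of $\alpha_j$ and lies on the negative side of $z$. The quotient $T=C/\Stab_G(C)$ is a compact manifold with right-angled corners. Let $\partial_0T$ and $\partial_1T$ be the parts of its boundary that come from translates of $t_0^\perp$ and $t_1^\perp$. They are disjoint.

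Take copies $T_1,\dots,T_m$ of $T$. Glue $T_i$ to $T_{i+1}$ by the identity of $\partial_1T$ for odd $i$, and by the identity of $\partial_0T$ for even $i$. The result $F_j$ is compact and has convex right-angled boundary. Its universal cover therefore develops onto a convex polyhedron $\til F_j\supset C\cup\alpha_j$. Let $D_j$ be the deck group, extended to $\HH^n$ so as to fix $s$.

We claim that every tile of $\til F_j$ over $T_i$ is the image of $C$ under a chart $\gamma w_i$ with $\gamma\in\Stab_\Gamma(s)$. This holds for $C$ itself. Crossing the wall corresponding to $\delta t^\perp$, where $\delta\in G$ and $t\in\{t_0,t_1\}$, leads to a tile over $T_{i'}$ with $i'=i\pm1$ and $w_{i'}=w_ir_t$. Its chart is
\[
 \gamma w_i\,\delta r_t\delta^{-1}=\gamma\,(w_i\delta w_i^{-1})(w_{i'}\delta^{-1}w_{i'}^{-1})\,w_{i'},
\]
which proves the claim. The case $i=1$ shows that $D_j<\Stab_\Gamma(s)$.

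A wall of $C$ with outward normal $\pm\delta z$ gives a wall of $\til F_j$ with outward normal $\pm\gamma(w_i\delta w_i^{-1})z$. Its sign thus depends only on the corresponding wall of $T$. The remaining walls of $\til F_j$ come from $\partial_0T_1$ and $\partial_0T_m$. They are end walls, because $t_0=p$ and $w_mt_0^\perp=t_m^\perp=p'^\perp$. This proves (a).

The double of $F_j$ is a cycle of $2m$ copies of $T$, glued alternately along $\partial_0T$ and $\partial_1T$. Shifting the cycle by two steps, in the appropriate direction, gives $\varphi_j$.
\end{proof}

Let $\cB_j$ be the $D_j$-invariant family consisting of the following caps:
\begin{itemize}
\item the \emph{end caps} $B(\nu)$, where $\nu$ is the outward normal of an end wall of $\til F_j$;
\item the \emph{side caps} $B(-\cos(\pi/m)s+\sin(\pi/m)\nu)$, where $\nu$ is the outward normal of a side wall;
\item the cap $B(s)$.
\end{itemize}
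We call $B(s)$ and the side caps \emph{pencil caps}. Each cap of $\cB_j$ is bounded by a $\Gamma$-translate of a base hyperplane, and its interior misses $\til F_j$.

Apart from $B(p)$, $B(p')$, $B(s)$ and $B(s')$, these caps miss $\mathbb B_R$ by Lemma~\ref{lem:deep}(ii). They therefore lie in $U_j$ by (R2). Setting $\cB=\bigcup_j\cB_j$, we conclude:
\begin{equation}\label{eq:caps}
 \text{the pencil caps of $\cB_j$ lie in $U_j$, and the caps of $\cB\setminus\cB_j$ miss $U_j$.}
\end{equation}
Distinct side walls have normals with $\ip\nu{\nu'}<-R$, by Lemma~\ref{lem:deep}(i) and the absence of rational isotropic vectors. By (R1), the side caps of $\cB_j$ are thus pairwise disjoint.

\begin{lemma}\label{lem:pingpong}
The group $D<\Gamma$ generated by all the $D_j$ is convex cocompact, and $\Stab_D(S_j)=D_j$. If a cap of $D\cB$ meets a pencil cap of $\cB_j$, then it belongs to $\cB_j$.
\end{lemma}
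\begin{proof}
A nontrivial element of $D_j$ commutes with the projection to $S_j$, and it moves $C_j$ off itself by (R1) and Lemma~\ref{lem:deep}(iii). So it maps the complement of $U_j$ into $U_j$. Hence a reduced word $\gamma=g_1\cdots g_h$, with $1\ne g_i\in D_{j_i}$ and $j_i\ne j_{i+1}$, maps the complement of $U_{j_h}$ into $U_{j_1}$.

The broken geodesic through $o,g_1o,g_1g_2o,\dots,\gamma o$ is a uniform quasi-geodesic by (R3). Its segments stay uniformly close to $Do$, because each $D_j$ acts cocompactly on a convex set. So $Do$ is quasiconvex, and $D$ is convex cocompact.

An element of $\Stab_D(S_j)\setminus D_j$ could be shortened to one with $j_1\ne j\ne j_h$. That element would map $S_j$ into $U_{j_1}$, which is impossible.

Finally, suppose that $\gamma B$ meets a pencil cap of $\cB_j$, where $B\in\cB$ and $h$ is as small as possible. If $h=0$, then $B\in\cB_j$ by~\eqref{eq:caps}. Otherwise $B\notin\cB_{j_h}$ by minimality, so $\gamma B\subset U_{j_1}$ by~\eqref{eq:caps}, and $j_1=j$. Now apply $g_1^{-1}$, which permutes the pencil caps of $\cB_j$, and use induction on $h$.
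\end{proof}

\subsection{A Coxeter polyhedron}

A \emph{Coxeter polyhedron} is a locally finite intersection of half-spaces whose dihedral angles are submultiples of $\pi$. It may have infinitely many facets. We next find one that has all the $\til F_j$ as facets.

\begin{prop}\label{prop:polyhedron}
There are a Coxeter polyhedron $\Pi$ and a group $\Gamma_\Pi<\Gamma$ acting cocompactly on it, such that:
\begin{enumerate}[label=(\alph*)]
\item every facet of $\Pi$ lies in a $\Gamma_0$-translate of a base hyperplane;
\item each $\til F_j$ is a facet of $\Pi$, and its stabilizer in $\Gamma_\Pi$ is $D_j$;
\item the facets adjacent to $\til F_j$ lie in the hyperplanes bounding the end caps and side caps of $\cB_j$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the pencils.} Fix $j$, and consider the $D$-translates of the pencil caps of $\cB_j$. By Lemma~\ref{lem:pingpong} they are pairwise disjoint, except that each translate of $B(s)$ meets the corresponding translates of the side caps. The closure of their complement in $\HH^n$ is thus a $D$-invariant Coxeter polyhedron $\Pi_j$ with dihedral angles $\pi/m$. The relative interior of $\til F_j$ lies in the relative interior of one of its facets. Let $W_j$ be the reflection group of $\Pi_j$, and set $\widehat D_j=W_j\rtimes D<\widehat\Gamma_j$.

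The group $\widehat D_j$ is convex cocompact. Indeed, let $Q$ be the Dirichlet domain of $D$ at an interior point of $\Pi_j$. It is finite-sided, and its closure misses the limit set of $D$. The hyperplanes bounding $\Pi_j$ are locally finite and form finitely many $D$-orbits, so they accumulate only on that limit set. Hence only finitely many of them meet $Q$. The Dirichlet domain $Q\cap\Pi_j$ of $\widehat D_j$ is therefore finite-sided. So $\widehat D_j$ is geometrically finite~\cite{Bo}, and it has no parabolic elements.

Let $\mathcal R_j$ be the set of $\widehat\Gamma_j$-conjugates of reflections in $\Delta_j$. Call an element of $\mathcal R_j\setminus\{r_s\}$ \emph{bad} if its hyperplane meets the relative interior of $\til F_j$. Since $F_j$ is compact, there are finitely many bad reflections up to conjugation by $D_j$. None of them lies in $\widehat D_j$: a reflection in this group belongs to $W_j$, as $D$ is torsion-free, and the stabilizer in $W_j$ of a relative interior point of $\til F_j$ is $\langle r_s\rangle$.

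By Theorem~\ref{thm:sep}, some finite-index subgroup $\widehat\Gamma_j'<\widehat\Gamma_j$ contains $\widehat D_j$ and no bad reflection. Let $\cS_j$ be the family of hyperplanes of the reflections in $\mathcal R_j\cap\widehat\Gamma'_j$. Its members are $\Gamma_0$-translates of members of the $j$-th pencil. It is invariant under $\widehat\Gamma'_j$, and in particular under its own reflections.

\emph{Step 2: the mirrors.} Let $\cM$ be the family of hyperplanes bounding the $D$-translates of all end caps. It consists of finitely many $D$-orbits and contains all the mirrors. By Lemma~\ref{lem:pingpong}, no member of $\cM$ meets the relative interior of any $\til F_j$.

Let $P$ range over representatives of these orbits. Up to the action of $D_j$, only finitely many translates $gP$ with $g\in\Gamma$ meet the relative interior of $\til F_j$, and for each of them $g\notin D\Stab_\Gamma(P)$. Also, $D_j$ has finite index in $\Stab_\Gamma(\til F_j)$, and the intersection of this stabilizer with $D$ is $D_j$. By Theorem~\ref{thm:sep}, there is a finite-index normal subgroup $N<\Gamma$ such that $g\notin ND\Stab_\Gamma(P)$ for all these finitely many $g$, and $ND\cap\Stab_\Gamma(\til F_j)=D_j$ for all $j$. Put
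\[
 \Gamma'=ND\cap\bigcap_j\widehat\Gamma_j' .
\]
This is a finite-index subgroup of $\Gamma$ containing $D$. No hyperplane of $\Gamma'\cM$ meets the relative interior of any $\til F_j$.

\emph{Step 3: the chamber.} The family $\cA=\Gamma'\cM\cup\bigcup_j\cS_j$ is locally finite and $\Gamma'$-invariant. Let $\Pi$ be the closure of the component of its complement that contains $o$. The stabilizer $\Gamma_\Pi$ of $\Pi$ in $\Gamma'$ acts cocompactly on $\Pi$, and (a) holds.

If one of two adjacent facets of $\Pi$ has mirror type, then they are orthogonal. Otherwise they lie in the same family $\cS_j$. Since $\cS_j$ is invariant under its own reflections, their angle is then a submultiple of $\pi$. So $\Pi$ is a Coxeter polyhedron.

The members of $\cA$ that meet $\mathbb B_R$ are exactly the base hyperplanes. Hence, inside $\mathbb B_R$, the polyhedron $\Pi$ is the closure of the complement of the caps $B(p)$, $B(s_j)$ and $B(s'_j)$. In particular, it has a facet in $S_j$ that agrees with $\til F_j$ near $\alpha_j$. No member of $\cA$ other than $S_j$ meets the relative interior of $\til F_j$; for $\cS_i$ with $i\ne j$, this follows by comparing types. Each wall of $\til F_j$ is cut out by a member of $\cA$. So the facet equals $\til F_j$, and (b) follows from the choice of $N$.

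Finally, members of $\cA$ meet at multiples of $\pi/m$, and a member that meets a hyperplane of mirror type is orthogonal to it. This gives (c).
\end{proof}

\subsection{The twisted gluing}

\begin{prop}\label{prop:gluing}
There is a closed hyperbolic manifold $\HH^n/\Lambda$ with $H<\Lambda$, such that $\til w\,pp'\,\til w^{-1}$ is an $m$-th power in $\til\Lambda$ for every link $\{p,p'\}$ and every $\til w\in\til W$. It contains a closed geodesic of length at most $2\varepsilon$.
\end{prop}

\begin{proof}
The quotient $X=\Pi/\Gamma_\Pi$ is a compact hyperbolic manifold with corners. Each facet has a type, and facets of the same type do not meet.

At most two facets of mirror type pass through any point, and if there are two, their types lie in different classes. At most two facets of pencil type pass through any point. Indeed, the normals of the facets through a point of a Coxeter polyhedron are linearly independent, while by Lemma~\ref{lem:deep}(i) their Gram matrix is that of vectors normal to a single pencil.

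\emph{Gluing along the mirrors.} Give each facet of mirror type the color $\lambda$ of its class. Take copies $X\times\{v\}$ for $v\in\ZZ_2^{2\ell}$, and glue $X\times\{v\}$ to $X\times\{v+c\}$ by the identity along each facet of color $c$. Distinct colors are linearly independent in pairs, and the colored facets are orthogonal to their neighbors. So the result $Y$ is a compact hyperbolic manifold with corners. Its facets have pencil type, and at most two of them pass through any point.

Let $W_\Pi$ be generated by the reflections in the facets of $\Pi$ of mirror type. The universal cover of $Y$ is the convex set $\til Y=W_\Pi\Pi$. The deck group is the kernel of the map $W_\Pi\rtimes\Gamma_\Pi\to\ZZ_2^{2\ell}$ that is given by the colors on $W_\Pi$ and is zero on $\Gamma_\Pi$. Every mirror $p^\perp$ contains a facet of $\Pi$, so $W<W_\Pi$ and the deck group contains $H$.

Call a facet of $Y$ \emph{special} if it lies over some $F_j$, and \emph{ordinary} otherwise. All facets of mirror type adjacent to $F_j$ have the same color. So each special facet is a copy of the double of some $F_j$, and it carries the isometry $\varphi=\varphi_j$. Special facets are pairwise disjoint, and they meet their neighbors at angle $\pi/m$.

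\emph{Gluing along the pencils.} Let $\Delta$ be a dihedral group of order $2m$. Identify every $\Delta_j$ with $\Delta$, in such a way that all the $r_{s_j'}$ become the same reflection $\omega$. Label each ordinary facet of $Y$ with the reflection of $\Delta$ that corresponds to its type. Glue the copies $Y\times\{g\}$, $g\in\Delta$, as follows:
\[
\begin{aligned}
 (x,g)&\sim(x,ga)&&\text{if $x$ lies on an ordinary facet with label $a$},\\
 (x,g)&\sim(\varphi(x),g\omega)&&\text{if $x$ lies on a special facet and $g$ is a rotation}.
\end{aligned}
\]
This pairs all the facets isometrically. Since $Y$ has no corners of codimension greater than two, we only need to check the cycles around the ridges.

If two ordinary facets meet at angle $\pi/h$, then so do their types, and the product of their labels has order $h$. So $2h$ wedges close up around this ridge, as required.

Now let $x$ lie on a special facet and on an ordinary facet with label $a$. The label is determined by the sign of the side wall containing $x$, so it is the same at every point $\varphi^i(x)$. Start at $(x,g)$, with $g$ a rotation, and cross the special and the ordinary facet alternately. After $2i$ crossings we are at $(\varphi^i(x),g(\omega a)^i)$. The action of $\varphi$ is free of order $m$, and $(\omega a)^m=1$. So the cycle first closes after $2m$ wedges of angle $\pi/m$, and the return map is the identity.

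We have obtained a closed hyperbolic manifold, possibly disconnected. Let $\HH^n/\Lambda$ be the component containing $Y\times\{1\}$. Normalize it so that the inclusion $\til Y\subset\HH^n$ covers the map $Y\times\{1\}\to\HH^n/\Lambda$. Then $H<\Lambda$.

\emph{The roots.} Fix a link $j=\{p,p'\}$ and $w\in W$. The segment $w\alpha_j$ lies on a ridge of $\til Y$, between an ordinary facet with label $\omega$, contained in $ws'^\perp$, and a special facet, contained in $wS_j$. Both facets lead from $Y\times\{1\}$ to $Y\times\{\omega\}$. They give two lifts $\til Y\to\HH^n$ of the map $Y\times\{\omega\}\to\HH^n/\Lambda$, namely $wr_{s'}w^{-1}$ and $wr_sy_j^{\pm1}w^{-1}$. Two lifts differ by a deck transformation, and $y_j$ commutes with $r_s$ and $r_{s'}$. Hence
\[
 w\,r_sr_{s'}\,y_j^{\pm1}\,w^{-1}\in\Lambda .
\]
This element has translation length $2\varepsilon$. It is the image of $\zeta=\til w\,(ss')(t_0t_1)^{\pm1}\til w^{-1}\in\til\Lambda$.

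The elements $ss'$ and $t_0t_1$ commute. We have $(sz)^2=-1$ and $ss'=-\exp(-\frac\pi m sz)$, so $(ss')^m=-1$ because $m$ is even. The recursion $t_{i+1}=2\cosh(\varepsilon)\,t_i-t_{i-1}$ gives $t_it_{i+1}=t_{i-1}t_i$. Therefore
\[
 (t_0t_1)^m=t_0t_1\cdot t_1t_2\cdots t_{m-1}t_m=t_0t_m=-pp'.
\]
So $\zeta^m=\til w\,(pp')^{\pm1}\til w^{-1}$, and $\til w\,pp'\,\til w^{-1}$ is the $m$-th power of $\zeta$ or of $\zeta^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Carry out the construction with $m=(4d)!$ and $\ell=m+1$. By Propositions~\ref{prop:gluing} and~\ref{prop:criterion}, the manifold $\HH^n/\Lambda$ has no spin cover of degree at most $2d$. Let $M$ be an orientable cover of it of degree at most $2$. Then $M$ has no spin cover of degree at most $d$.

The systole of $M$ is at most $4\varepsilon$, and $\varepsilon$ can be arbitrarily small. On the other hand, systoles are bounded below within each commensurability class; compare~\cite{BT}. In a non-arithmetic class, this holds because the commensurator is a lattice, by Margulis' theorem. In an arithmetic class, it holds because the eigenvalues involved are algebraic integers of bounded degree. So our examples fall into infinitely many commensurability classes.
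\end{proof}

\section{Exotic spheres}\label{sec:exotic}

For $n\ge5$, concordance classes of smoothings of a closed smooth $n$-manifold $N$ correspond to $[N,\mathrm{Top}/\mathrm O]$, and concordant smoothings are diffeomorphic~\cite{KS}. In particular, $\pi_n(\mathrm{Top}/\mathrm O)$ is the group $\Theta_n$ of homotopy spheres. The next lemma is a standard computation; see~\cite{BKM} for related ones in low dimensions. We write $\eta$ for the suspended Hopf map.

\begin{lemma}\label{lem:absorb}
Let $N$ be a closed oriented non-spin manifold of dimension $n\ge6$, and let $\xi\in\Theta_{n-1}$ have order $2$. Set $\Sigma=\xi\circ\eta\in\Theta_n$. Then $N\mathbin{\#}\Sigma$ is diffeomorphic to $N$.
\end{lemma}
\begin{proof}
The smoothing $N\mathbin{\#}\Sigma$ is classified by the composite
\[
 N\longrightarrow S^n\xrightarrow{\ \eta\ }S^{n-1}\xrightarrow{\ \xi\ }\mathrm{Top}/\mathrm O,
\]
where the first map has degree one. Since $2\xi=0$, the map $\xi$ extends over the Moore space $P=S^{n-1}\cup_2e^n$. It suffices to show that $N\to P$ is null-homotopic.

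We have $\pi_{n-1}(P)=\pi_n(P)=\ZZ_2$, the second group is generated by $\eta$, and the first $k$-invariant of $P$ is $\Sq^2$. The only obstruction to a null-homotopy therefore lies in the cokernel of
\[
 \Sq^2\colon H^{n-2}(N;\ZZ_2)\longrightarrow H^n(N;\ZZ_2).
\]
By Wu's formula, this map is multiplication by $w_2(N)\ne0$. It is onto by Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
Adams~\cite{Ad} constructed an element $\mu$ of order $2$ in the stable stem $\pi^s_{n-1}$ with $\mu\eta\ne0$. Since $n-1\equiv1\pmod8$, the Kervaire--Milnor map from $\Theta_{n-1}$ to the cokernel of the $J$-homomorphism is a split surjection, by Brumfiel~\cite{Br}. So $\mu$ is represented by a homotopy sphere $\xi$ of order $2$.

The sphere $\Sigma=\xi\circ\eta$ represents $\mu\eta$. This class is nonzero in the cokernel of $J$, because $\pi_n(\mathrm O)=0$. Hence $\Sigma$ is exotic. Take $M$ as in Theorem~\ref{thm:main}, and apply Lemma~\ref{lem:absorb} to each cover of $M$ of degree at most $d$.
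\end{proof}

\end{document}
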